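\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\title[The Vlasov-Monge-Amp\`ere system]{Global regularity of the
  Vlasov-Monge-Amp\`ere system with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q83, 35J96, 35B65, 49Q22.}
\keywords{Vlasov-Monge-Amp\`ere system, Euler-Monge-Amp\`ere system, global
  regularity, optimal transport, mean-field limit}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\W{\mathcal{W}}
\def\Id{\mathbb{I}}
\def\pa{\partial}
\def\grad{\nabla}
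\def\dd{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\adj}{adj}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove global regularity for the Vlasov-Monge-Amp\`ere (VMA) system of
Brenier \& Loeper, the kinetic form of the Euler-Monge-Amp\`ere system. In
every dimension, each positive smooth periodic datum which decays in velocity
launches a unique global smooth solution, with no assumption of smallness or
symmetry. For nonnegative data, breakdown can only occur through the formation
of vacuum. The proof rests on a new estimate: the convexity of the
Monge-Amp\`ere potential excludes conjugate points, and this makes the density
inherit the modulus of continuity of the force. As consequences, for positive
data, weak solutions are unique and Brenier's particle model converges for all
time. We also prove global regularity in the whole space.
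\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}
This paper addresses the large-data Cauchy problem for the
Vlasov-Monge-Amp\`ere (VMA) system
\begin{subequations}\label{eqs:VMA}
\begin{align}
 \pa_tf+v\cdot\grad_xf-\kappa\grad\phi\cdot\grad_vf&=0,\label{eq:vlasov}\\
 \det(\Id-D^2\phi)&=\rho:=\int_{\R^n}f\dd v.\label{eq:MA}
\end{align}
\end{subequations}
The unknowns are a distribution function $f(x,v,t)\geq0$, with initial value
$f_0$, and a potential $\phi(x,t)$, normalized by $\phi(0,t)=0$. The position
$x$ lies in the torus $\T^n=\R^n/\Z^n$ or in $\R^n$, with $n\geq2$, and
$v\in\R^n$. The interaction is repulsive, $\kappa>0$. Equation \eqref{eq:MA} is
solved on its elliptic branch:
\begin{equation}\label{eq:psi}
 \psi(x,t):=\tfrac12|x|^2-\phi(x,t)\quad\text{is convex in }x.
\end{equation}

Brenier \& Loeper \cite{BL} derived \eqref{eqs:VMA} as an approximation of
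Arnold's geodesic formulation of the incompressible Euler equations. It is the
continuum version of a particle model of Brenier \cite{Br00}. Linearizing the
determinant gives the Vlasov-Poisson system, $-\Delta\phi=\rho-1$, for which
large-data global regularity goes back to \cite{UO} in two dimensions and to
\cite{Pf,LP} in three. For the VMA system, \cite{BL} provides global weak
solutions, without uniqueness, and smooth periodic solutions for a short time.
Global existence of smooth solutions was left open there, the obstacle being
the nonlinearity of \eqref{eq:MA}; see \cite[Section 4]{BL}. The most recent
wellposedness result that we know of, due to Baradat, Ertzbischoff \& Han-Kwan
\cite[Section 3.4]{BEH}, is also local in time, and it requires $\rho$ to be
close to $1$.

Monokinetic solutions, $f=\rho\,\delta(v-u)$, are governed by the pressureless
Euler-Monge-Amp\`ere (EMA) system \cite{Lo05},
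\begin{equation}\label{eq:EMA}
 \pa_t\rho+\grad\cdot(\rho u)=0,\qquad
 \pa_tu+u\cdot\grad u=-\kappa\grad\phi,\qquad
 \det(\Id-D^2\phi)=\rho.
\end{equation}
Tadmor \& Tan \cite{TT} showed that radial solutions of \eqref{eq:EMA} obey a
critical threshold in the sense of \cite{ELT}: they stay smooth when
\begin{equation}\label{eq:CT}
 |u_0'(r)|<\sqrt{\kappa(1-2\phi_0''(r))}\quad\text{at every radius }r,
\end{equation}
and they blow up otherwise. They also raised the question of global regularity
without symmetry. Subsequent work treats radial solutions with damping
\cite{Lu} and local solutions with a free boundary \cite{LL}.

We solve the global regularity problem at the kinetic level, for positive data
of arbitrary size and without symmetry. Fix $q>n+2$, write
$\jb{v}=(1+|v|^2)^{1/2}$, and let $\W^k$ be the space of functions $g(x,v)$ with
\[
 \|g\|_k:=\sum_{j=0}^k\big\|\jb{v}^qD_{x,v}^jg\big\|_{L^\infty(\R^n\times\R^n)}<\infty .
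\]
Functions on $\T^n$ are identified with periodic functions on $\R^n$. We call
$(f,\phi)$ a \emph{regular solution} if the following holds on each compact
subinterval $[0,T]$ of its interval of definition: $\grad\phi$ and $D^2\phi$
are continuous and bounded on $\R^n\times[0,T]$, the matrix $\Id-D^2\phi$ is
uniformly positive definite, $\|f(t)\|_1$ is bounded, $f$ is constant along the
characteristics of \eqref{eq:vlasov}, and \eqref{eq:MA} holds pointwise. If
$f_0$ is $C^1$, then so is $f$, and the solution is classical.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $\kappa>0$. Let $f_0\in\W^1$ be a probability density on
$\T^n\times\R^n$ with $\rho_0>0$. Then the VMA system \eqref{eqs:VMA} on $\T^n$
has a unique maximal regular solution, defined on $[0,T_*)$, with the following
properties.
\begin{itemize}
\item Global regularity: if $f_0>0$ everywhere, then $T_*=\infty$. More
 generally, if $f_0>0$ on $\T^n\times B_R(v_*)$ for some open ball $B_R(v_*)$,
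 then
 \begin{equation}\label{eq:lifespan}
  T_*\geq\frac{2R}{\kappa\sqrt n}.
 \end{equation}
\item Breakdown requires vacuum: if $T_*<\infty$, then
 \begin{equation}\label{eq:vacuum}
  \liminf_{t\to T_*}\ \min_{x\in\T^n}\rho(x,t)=0.
 \end{equation}
\item Persistence of smoothness: if $f_0\in\W^k$, then $\|f(t)\|_k$ is locally
 bounded on $[0,T_*)$. If $f_0$ is smooth and all its derivatives decay rapidly
 in $v$, then $f$ and $\phi$ are $C^\infty$ in all variables.
\end{itemize}
\end{theorem}

\begin{remark}[{\bf No threshold at positive temperature}]
The theorem gives a global classical solution for every local Maxwellian
\begin{equation}\label{eq:maxwellian}
 f_0^\vartheta(x,v)=\frac{\rho_0(x)}{(2\pi\vartheta)^{n/2}}
 \exp\Big(-\frac{|v-u_0(x)|^2}{2\vartheta}\Big),\qquad\vartheta>0,
\end{equation}
where $\rho_0>0$ has mean one and $\rho_0,u_0\in C^1(\T^n)$ are otherwise
arbitrary. Thus any positive temperature removes the blowup of the EMA system.
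As $\vartheta\to0$, these solutions converge to the EMA solution for as long as
the latter is smooth; see Corollary \ref{cor:cold}.
\end{remark}

\begin{remark}[{\bf The role of positivity}]
The bound \eqref{eq:lifespan} involves no norm of $f_0$, and it gives
$T_*=\infty$ as soon as $f_0>0$ for all large $|v|$. Some assumption of this
kind is needed. Proposition \ref{prop:example} exhibits compactly supported
smooth data, with $\rho_0\equiv1$, for which $T_*$ is arbitrarily small.
\end{remark}

Let us describe the proof. The force $F=-\kappa\grad\phi$ is always bounded. For
positive data this keeps $\rho$ between two positive constants on bounded time
intervals, and Caffarelli's theory gives $F\in C^\alpha$ for some small
$\alpha>0$. These facts are collected in Section \ref{sec:prelim}. They do not
control the characteristic flow, since a $C^\alpha$ force need not even have
unique trajectories. We use one more property of the force, which comes from
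\eqref{eq:psi}:
\begin{equation}\label{eq:onesided}
 \grad F=\kappa(D^2\psi-\Id)\geq-\kappa\Id .
\end{equation}
Because of \eqref{eq:onesided}, the \emph{two-point} problem for the
characteristics is stable on time intervals of length $\kappa^{-1/2}$, however
large $D^2\psi$ may be. In Section \ref{sec:density} we deduce that on such an
interval
\begin{equation}\label{eq:keyintro}
 \|\rho(t)\|_{C^\alpha}\leq C\|f_0\|_1\Big(1+\sup_{s\leq t}\,[F(s)]_\alpha\Big),
\end{equation}
where $[\,\cdot\,]_\alpha$ is the H\"older seminorm in $x$ and $C$ does not
depend on the size of $\grad F$. Schauder theory for \eqref{eq:MA} then bounds
$D^2\psi$, and Theorem \ref{thm:main} follows in Section \ref{sec:GWP}.

Estimate \eqref{eq:keyintro} is the main new ingredient. It is built from known
tools. The absence of conjugate points is the classical Sturm-Rauch comparison.
Characteristics were parametrized by their endpoints by Bardos \& Degond
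\cite{BD} and by Han-Kwan, Nguyen \& Rousset \cite{HNR}, in regimes where
$\grad F$ is small. The Jacobian of this parametrization is handled through its
divergence structure, a device for which we refer to \cite{BN}.

Section \ref{sec:stability} combines Theorem \ref{thm:main} with a weak-strong
stability estimate. For positive data in $\W^1$, this yields uniqueness among
weak solutions and the mean-field limit of Brenier's particle model on every
time interval. In Section \ref{sec:whole} we pass to the setting of \cite{TT},
the whole space with a uniform background.

\begin{theorem}\label{thm:whole}
Let $n\geq2$ and $\kappa>0$, and let $f_0\in\W^1$ be positive on
$\R^n\times\R^n$. Assume that $f_0(x,v)=f_\infty(v)$ for $|x|\geq R_0$, and that
\[
 \int_{\R^n}f_\infty\dd v=1,\qquad\int_{\R^n}(\rho_0-1)\dd x=0 .
\]
Then the VMA system \eqref{eqs:VMA} on $\R^n$ has a unique global regular
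solution with $\grad\phi\in L^\infty_{\rm loc}([0,\infty);L^2(\R^n))$. If
$f_0\in\W^k$, then $\|f(t)\|_k$ is locally bounded on $[0,\infty)$.
\end{theorem}

No stability condition is placed on $f_\infty$. The theorem covers
\eqref{eq:maxwellian} for all neutral, compactly supported perturbations
$(\rho_0-1,u_0)$ with $\rho_0>0$, including radial ones which violate
\eqref{eq:CT}. We close the paper with the cases that our argument does not
reach.

\section{Preliminaries: the Monge-Amp\`ere force and its characteristics}\label{sec:prelim}

\subsection{The Monge-Amp\`ere equation}
We use Caffarelli's interior estimates \cite{Ca90,Ca91} in the following form;
see also \cite[Chapter 4]{Fi} and \cite{FJM}. Let $S$ be a convex open set with
$B_6\subset S\subset B_{11}$, and let $w$ be a convex Alexandrov solution of
$\det D^2w=g$ in $S$, with $w=0$ on $\pa S$ and $0<\lambda\leq g\leq\Lambda$.
Then $\|w\|_{C^{1,\alpha}(B_3)}\leq C$, where $\alpha\in(0,1)$ and $C$ depend
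only on $n,\lambda,\Lambda$. If moreover $\|g\|_{C^\beta(S)}\leq H$ with
$\beta\in(0,1)$, then $\|w\|_{C^{2,\beta}(B_3)}\leq C(n,\lambda,\beta,H)$.

\begin{lemma}\label{lem:MA}
Let $\psi=\frac12|x|^2-\phi$ be a convex Alexandrov solution of
$\det D^2\psi=\rho$ in $\R^n$, with $0<\lambda\leq\rho\leq\Lambda$ and
$|\grad\phi|\leq L$.
\begin{itemize}
\item[(a)] There are $\alpha\in(0,1)$ and $C$, depending only on
 $n,\lambda,\Lambda,L$, such that $[\grad\phi]_\alpha\leq C$.
\item[(b)] If $\|\rho\|_{C^{k,\beta}}\leq H$ with $k\geq0$ and $\beta\in(0,1)$,
 then there is $M=M(n,\lambda,L,k,\beta,H)$ such that
 $\|D^2\psi\|_{C^{k,\beta}}\leq M$ and
 \begin{equation}\label{eq:M}
  M^{-1}\Id\leq D^2\psi\leq M\Id .
 \end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
Given $x_0\in\R^n$ and a subgradient $p_0\in\pa\psi(x_0)$, set
\[
 w(z)=L^{-2}\big(\psi(x_0+Lz)-\psi(x_0)-L\,p_0\cdot z\big)-32 .
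\]
Then $\det D^2w=\rho(x_0+Lz)$. Since $\phi$ is $L$-Lipschitz and
$|p_0-x_0|\leq L$, we have $\big|w(z)+32-\frac12|z|^2\big|\leq2|z|$. Hence
$S=\{w<0\}$ lies between $B_6$ and $B_{11}$, and the interior estimates apply
uniformly in $x_0$. This gives (a), and the bound on $D^2\psi$ for $k=0$. The
lower bound in \eqref{eq:M} follows from $\det D^2\psi\geq\lambda$. The equation
is now uniformly elliptic, and linear Schauder theory gives the case $k\geq1$.
\end{proof}

For periodic $\phi$, the bound on $\grad\phi$ is automatic. Indeed, convexity
gives $\pm\pa_i\psi(x)\leq\psi(x\pm e_i)-\psi(x)=\pm x_i+\frac12$. Therefore
\begin{equation}\label{eq:A}
 |\pa_i\phi|\leq\tfrac12,\qquad|F|\leq A_0:=\tfrac12\kappa\sqrt n .
\end{equation}
Solvability on the torus is due to Cordero-Erausquin \cite{CE}. For a
probability density $\rho$ on $\T^n$, the optimal map from $\rho$ to the
Lebesgue measure, for the squared distance, has the form
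$\grad\psi=x-\grad\phi$ with $\phi$ periodic and $\psi$ convex. If $\rho$ lies
between two positive constants, then $\phi$ is unique up to a constant, and
$\psi$ is an Alexandrov solution of $\det D^2\psi=\rho$. Conversely, a periodic
$C^2$ solution of \eqref{eq:MA} with $D^2\psi>0$ gives the optimal map.

We write $W_2$ for the quadratic Wasserstein distance and $1$ for the Lebesgue
measure. In the periodic setting, the \emph{law} of a random position
$X\in\R^n$ means the law of its class in $\T^n$. Thus $W_2(\sigma,\nu)$ is the
minimum of $\|X-Y\|_{L^2}$ over random pairs with laws $\sigma$ and $\nu$. A
minimizing pair is called \emph{optimal}. The next lemma is a version of the
stability bounds of Manole, Balakrishnan, Niles-Weed \& Wasserman \cite{MBNW}.

\begin{lemma}\label{lem:OT}
Let $\phi\in C^2(\T^n)$ solve $\det(\Id-D^2\phi)=\rho$, and assume \eqref{eq:M}.
Let $\sigma,\nu$ be any probability measures on $\T^n$, and let $(X,Y)$ be an
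optimal pair with these laws. Then
\[
 \|Y-\grad\psi(X)\|_{L^2}\leq M^2\,W_2(\sigma,\rho)+M\,W_2(\nu,1).
\]
\end{lemma}
\begin{proof}
Let $\psi^*$ be the Legendre transform of $\psi$. The function
$\chi=\frac12|y|^2-\psi^*$ is periodic, and
\[
 \mathcal B(x,y):=\psi(x)+\psi^*(y)-x\cdot y=\tfrac12|x-y|^2-\phi(x)-\chi(y).
\]
Consequently, $(X,Y)$ minimizes the expectation of $\mathcal B$ among pairs with
laws $\sigma,\nu$. Since $\psi^*$ also satisfies \eqref{eq:M},
\[
 \tfrac1{2M}|y-\grad\psi(x)|^2\leq\mathcal B(x,y)\leq\tfrac M2|y-\grad\psi(x)|^2 .
\]
Take an optimal pair $(Z',Y')$ with laws $(\grad\psi)_\sharp\sigma$ and $\nu$,
and use $(\grad\psi^*(Z'),Y')$ as a competitor. We obtain
$\|Y-\grad\psi(X)\|_{L^2}\leq M\,W_2((\grad\psi)_\sharp\sigma,\nu)$. Finally,
$\grad\psi$ is $M$-Lipschitz and pushes $\rho$ forward to $1$, so that
$W_2((\grad\psi)_\sharp\sigma,1)\leq M\,W_2(\sigma,\rho)$. The triangle
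inequality completes the proof.
\end{proof}

\subsection{Transport by a bounded force}
We single out the properties of the VMA force that will be used.

\begin{definition}
A field $F:\R^n\times[0,T]\to\R^n$ is an admissible force with bound $A$ if $F$
and $\grad F$ are continuous and bounded, $|F|\leq A$, and $\grad F$ is
symmetric with $\grad F\geq-\kappa\Id$.
\end{definition}

Given such a force, let $(X(s),V(s))$ solve $\dot X=V$, $\dot V=F(X,s)$ with
$(X,V)(t)=(x,v)$. This flow is $C^1$ and preserves the Lebesgue measure. The
solution of the linear Vlasov equation with datum $f_0\in\W^1$, and its density,
are
\begin{equation}\label{eq:linear}
 f(x,v,t)=f_0\big(X(0),V(0)\big),\qquad\rho(x,t)=\int_{\R^n}f(x,v,t)\dd v .
\end{equation}
The bound on $F$ gives
\begin{equation}\label{eq:drift}
 |V(0)-v|\leq At,\qquad|X(0)-x+tv|\leq\tfrac12At^2 ,
\end{equation}
and in particular $\jb{V(0)}^{-q}\leq(1+At)^q\jb{v}^{-q}$. It follows that, for
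$0\leq t\leq T$ and with $C=C(n,q,A,T)$,
\begin{align}
 |\rho(x,t)|&\leq C\|f_0\|_0,\label{eq:upper}\\
 |\rho(x,t)-\rho_0(x)|&\leq Ct\,\|f_0\|_1,\label{eq:shorttime}\\
 \|f(t)\|_1&\leq C\exp\big(t\|\grad F\|_{L^\infty}\big)\|f_0\|_1.\label{eq:lip}
\end{align}
For \eqref{eq:shorttime} we integrated
$|f(x,v,t)-f_0(x,v)|\leq Ct\jb{v}^{1-q}\|f_0\|_1$. For \eqref{eq:lip} we applied
Gr\"onwall's inequality to the linearized flow.

\section{Two-point dynamics and regularity of the density}\label{sec:density}
This section concerns the linear problem \eqref{eq:linear}, and no periodicity
is assumed. Denote the modulus of continuity of the force by
\[
 \omega(r,s)=\sup_{|x-x'|\leq r}|F(x,s)-F(x',s)| .
\]

\begin{theorem}\label{thm:density}
Let $F$ be an admissible force on $[0,t]$ with bound $A$, where
$0<t\leq\kappa^{-1/2}$, and let $f_0\in\W^1$. Then for all $x,x'\in\R^n$,
\begin{equation}\label{eq:key}
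 |\rho(x,t)-\rho(x',t)|\leq C\|f_0\|_1\Big(|x-x'|+\int_0^t\omega\big(2|x-x'|,s\big)\dd s\Big),
\end{equation}
where $C$ depends only on $n,q,\kappa,A$. In particular, \eqref{eq:keyintro}
holds for every $\alpha\in(0,1)$.
\end{theorem}

The time $t\in(0,\kappa^{-1/2}]$ is fixed throughout the proof. Norms of
matrices are operator norms.

\subsection{Absence of conjugate points}
Since $\grad F\geq-\kappa\Id$, the inequality
\begin{equation}\label{eq:z}
 z\cdot\ddot z\geq-\kappa|z|^2
\end{equation}
holds when $z$ is the difference of two solutions of $\ddot\gamma=F(\gamma,s)$.
It also holds when $z$ is a Jacobi field, that is, a solution of
$\ddot z=\grad F(\gamma(s),s)z$.

\begin{lemma}\label{lem:comparison}
Let $z\in C^2([0,t];\R^n)$ satisfy \eqref{eq:z}. Then
\begin{equation}\label{eq:maxprinciple}
 \max_{[0,t]}|z|\leq\tfrac87\max\big\{|z(0)|,|z(t)|\big\}.
\end{equation}
If in addition $z(t)=0$, then
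\begin{equation}\label{eq:ends}
 t|\dot z(t)|\leq2|z(0)|\qquad\text{and}\qquad z(0)\cdot\dot z(0)\leq0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $m=\max|z|$ and $r_\epsilon=(|z|^2+\epsilon^2)^{1/2}$. Then
\[
 \ddot r_\epsilon=\frac{z\cdot\ddot z}{r_\epsilon}+\frac{|\dot z|^2}{r_\epsilon}
 -\frac{(z\cdot\dot z)^2}{r_\epsilon^3}\geq\frac{z\cdot\ddot z}{r_\epsilon}\geq-\kappa m .
\]
Letting $\epsilon\to0$, we find that $|z(s)|-\frac12\kappa m\,s(t-s)$ is convex.
Hence
\begin{equation}\label{eq:chord}
 |z(s)|\leq\frac{t-s}{t}|z(0)|+\frac st|z(t)|+\frac{\kappa m}{2}s(t-s).
\end{equation}
The last term is at most $m/8$, because $\kappa t^2\leq1$. This gives
\eqref{eq:maxprinciple}.

Now let $z(t)=0$. Divide \eqref{eq:chord} by $t-s$ and let $s\to t$ to get
\[
 t|\dot z(t)|\leq|z(0)|+\tfrac12m\leq2|z(0)| .
\]
Moreover, $|z(s)|^2\leq(t-s)\int_0^t|\dot z|^2$, and therefore
\[
 -z(0)\cdot\dot z(0)=\int_0^t\big(|\dot z|^2+z\cdot\ddot z\big)\dd s
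 \geq\Big(1-\frac{\kappa t^2}{2}\Big)\int_0^t|\dot z|^2\dd s\geq0 .\qedhere
\]
\end{proof}

We now label the characteristics which reach $x$ at time $t$ by their mean
velocity $\eta$.

\begin{proposition}\label{prop:twopoint}
For all $x,\eta\in\R^n$, the problem
\begin{equation}\label{eq:BVP}
 \ddot\gamma=F(\gamma,s),\qquad\gamma(0)=x-t\eta,\qquad\gamma(t)=x
\end{equation}
has exactly one solution. Its final velocity $P(x,\eta)=\dot\gamma(t)$ and its
initial velocity $Q(x,\eta)=\dot\gamma(0)$ are $C^1$ in $\eta$, and they have
the following properties.
\begin{itemize}
\item[(a)] $P(x,\cdot)$ is an orientation preserving diffeomorphism of $\R^n$,
 and $|\grad_\eta P|\leq2$.
\item[(b)] $\grad_\eta Q$ is symmetric and positive semidefinite.
\item[(c)] $|P-\eta|\leq\frac12At$ and $|Q-\eta|\leq\frac12At$.
\item[(d)] $\displaystyle|P(x,\eta)-P(x',\eta)|+|Q(x,\eta)-Q(x',\eta)|
 \leq\int_0^t\omega(2|x-x'|,s)\dd s$.
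\end{itemize}
\end{proposition}
\begin{proof}
Fix $x$. Let $X(s)$ be the characteristic with $(X,V)(t)=(x,v)$, and consider
the $C^1$ map $E(v)=(x-X(0))/t$. For $\xi\in\R^n$, the Jacobi field
$z(s)=\grad_vX(s)\xi$ satisfies
\[
 z(t)=0,\qquad\dot z(t)=\xi,\qquad z(0)=-t\,\grad E(v)\xi .
\]
By \eqref{eq:ends}, $|\xi|\leq2|\grad E(v)\xi|$. Thus $E$ is a local
diffeomorphism. By \eqref{eq:drift}, $E(v)-v$ is bounded, so $E$ is proper and
has degree one. A proper local diffeomorphism of $\R^n$ is a covering map, hence
a diffeomorphism. This proves the unique solvability of \eqref{eq:BVP}, as well
as (a), with $P(x,\cdot)=E^{-1}$. It also shows that $\gamma$ and $\dot\gamma$
are $C^1$ in $\eta$.

For (b), consider the Jacobi fields $z_\xi=\grad_\eta\gamma\,\xi$. They satisfy
\[
 z_\xi(t)=0,\qquad z_\xi(0)=-t\xi,\qquad\dot z_\xi(0)=\grad_\eta Q\,\xi .
\]
The symmetry of $\grad F$ makes the Wronskian
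$\dot z_\xi\cdot z_\zeta-z_\xi\cdot\dot z_\zeta$ constant in $s$. It vanishes at
$s=t$, and its vanishing at $s=0$ says that $\grad_\eta Q$ is symmetric. The
second inequality in \eqref{eq:ends} reads $\xi\cdot\grad_\eta Q\,\xi\geq0$.

Next, integrating \eqref{eq:BVP} gives
\begin{equation}\label{eq:PQ}
 P=\eta+\int_0^t\frac st\,F(\gamma(s),s)\dd s,\qquad
 Q=\eta-\int_0^t\frac{t-s}{t}\,F(\gamma(s),s)\dd s,
\end{equation}
which implies (c). Finally, let $\gamma$ and $\tilde\gamma$ correspond to
$(x,\eta)$ and $(x',\eta)$. Their difference equals $x-x'$ at both ends of
$[0,t]$. By \eqref{eq:maxprinciple}, $|\gamma-\tilde\gamma|\leq2|x-x'|$ on the
whole interval, and (d) follows from \eqref{eq:PQ}.
\end{proof}

\subsection{The density estimate}
Proposition \ref{prop:twopoint} gives no pointwise control on how
$\grad_\eta P$ depends on $x$, and no upper bound on $\grad_\eta Q$. Both
difficulties are removed by integrating by parts in $\eta$. We use the
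following identity, valid in the sense of distributions for $C^1$ maps
$P,\tilde P$ of $\R^n$:
\begin{equation}\label{eq:piola}
 \begin{gathered}
 \det\grad P-\det\grad\tilde P=\grad\cdot\big(\mathsf A\,(P-\tilde P)\big),\\
 \mathsf A=\int_0^1\adj\big(\theta\grad P+(1-\theta)\grad\tilde P\big)\dd\theta .
 \end{gathered}
\end{equation}
For smooth maps it follows from Jacobi's formula and the Piola identity. It
extends to $C^1$ maps by mollification.

\begin{proof}[Proof of Theorem \ref{thm:density}]
By mollification we may assume that $f_0$ is $C^1$. Write $K=\|f_0\|_1$ and
\[
 \delta=\int_0^t\omega(2|x-x'|,s)\dd s .
\]
We regard $P,Q$ and $g:=f_0(x-t\eta,Q)$ as functions of $\eta$, and we denote by
$\tilde P,\tilde Q,\tilde g$ the same functions with $x'$ in place of $x$. The
change of variables $v=P(\eta)$ in \eqref{eq:linear} gives
\[
 \rho(x,t)=\int_{\R^n}g\,\det\grad P\dd\eta .
\]
Therefore
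\[
 \rho(x,t)-\rho(x',t)=\int_{\R^n}(g-\tilde g)\det\grad\tilde P\dd\eta
 +\int_{\R^n}g\,\big(\det\grad P-\det\grad\tilde P\big)\dd\eta=I+II .
\]
Below, (a)--(d) refer to Proposition \ref{prop:twopoint}.

By (c), the segment from $Q$ to $\tilde Q$ stays within distance $\frac12At$ of
$\eta$. Hence (d) gives $|g-\tilde g|\leq CK\jb{\eta}^{-q}(|x-x'|+\delta)$. By
(a), $0<\det\grad\tilde P\leq2^n$. We conclude that
\begin{equation}\label{eq:I}
 |I|\leq CK\big(|x-x'|+\delta\big).
\end{equation}

To estimate $II$, we first bound $g$ in $W^{1,1}(\R^n)$. By (b), the norm of
$\grad Q$ is at most its trace. Together with (c), this gives
\[
 |g|+|\grad g|\leq CK\jb{\eta}^{-q}\big(1+\grad\cdot Q\big).
\]
Integrate by parts on large balls. The boundary terms tend to zero, because
$Q-\eta$ is bounded, and we get
\[
 \int_{\R^n}\jb{\eta}^{-q}\,\grad\cdot Q\dd\eta
 =n\int_{\R^n}\jb{\eta}^{-q}\dd\eta-\int_{\R^n}\grad\jb{\eta}^{-q}\cdot(Q-\eta)\dd\eta\leq C .
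\]
Thus $\|g\|_{W^{1,1}}\leq CK$. Now apply \eqref{eq:piola}. By (a) we have
$|\mathsf A|\leq2^{n-1}$, and by (d) we have $|P-\tilde P|\leq\delta$. The field
$\mathsf A(P-\tilde P)$ and its divergence are both bounded, so
\eqref{eq:piola} may be tested against $g\in W^{1,1}$. The result is
\begin{equation}\label{eq:II}
 |II|=\Big|\int_{\R^n}\grad g\cdot\mathsf A\,(P-\tilde P)\dd\eta\Big|\leq CK\delta .
\end{equation}
Estimates \eqref{eq:I} and \eqref{eq:II} prove \eqref{eq:key}. To obtain
\eqref{eq:keyintro}, use \eqref{eq:key} for $|x-x'|\leq1$ and \eqref{eq:upper}
for $|x-x'|>1$.
\end{proof}

\subsection{A comparison with the Vlasov-Poisson system}
For the Vlasov-Poisson system, the hard step is to bound $\rho$. Once this is
done, $\|\grad F\|_{L^\infty}$ grows at most like the logarithm of
$\|\grad\rho\|_{L^\infty}$, and this logarithm compensates for the exponential
in \eqref{eq:lip}.

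For the VMA system the situation is reversed. The bound on $\rho$ is immediate
from \eqref{eq:A} and \eqref{eq:upper}, but the logarithmic estimate is not
available. A density which lies between two positive constants does not even
guarantee $D^2\psi\in L^p$ for a prescribed $p>1$ \cite{Wa}, and the Schauder
constants grow like a power of the H\"older norm of $\rho$ \cite{FJM}. Combining
such bounds with \eqref{eq:lip} gives only a short time of existence. Theorem
\ref{thm:density} avoids this loop, because its right-hand side is controlled by
Lemma \ref{lem:MA}(a), which needs no regularity of $\rho$.

\section{Global wellposedness}\label{sec:GWP}
The local theory is given first, in the form needed for continuation.

\begin{proposition}\label{prop:local}
Let $f_0$ be a probability density on $\T^n\times\R^n$ with $\|f_0\|_1\leq K$
and $\rho_0\geq2\lambda>0$. Then \eqref{eqs:VMA} has a periodic regular solution
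on $[0,\tau]$, where $\tau>0$ depends only on $n,q,\kappa,K,\lambda$. Two
periodic regular solutions with the same datum agree wherever both are defined.
\end{proposition}
\begin{proof}
By \eqref{eq:upper} and \eqref{eq:shorttime}, we can fix
$\tau\leq\kappa^{-1/2}$ and $\Lambda$, depending only on the listed quantities,
with the following property. For every periodic admissible force with bound
$A_0$, the density \eqref{eq:linear} is a probability density with
$\lambda\leq\rho\leq\Lambda$ on $[0,\tau]$. Let $\alpha$ and $C_1$ be the
constants of Lemma \ref{lem:MA}(a) for these $\lambda,\Lambda$ and
$L=\frac12\sqrt n$. By Theorem \ref{thm:density}, there is $H\geq1$ such that
$\|\rho(t)\|_{C^\alpha}\leq H$ whenever the force also satisfies
$[F(s)]_\alpha\leq\kappa C_1$ on $[0,\tau]$.

Let $\mathcal D$ be the set of probability densities $\sigma$ on $\T^n$ with
$\lambda\leq\sigma\leq\Lambda$ and $\|\sigma\|_{C^\alpha}\leq H$. It is
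nonempty and compact in $C(\T^n)$, so $W_2$ induces the uniform topology on it.
Hence $\mathcal K=C([0,\tau];\mathcal D)$ is complete for the distance
$\sup_tW_2(\sigma(t),\tilde\sigma(t))$.

For $\sigma\in\mathcal K$, let $\phi_\sigma(t)$ be the periodic solution of
$\det(\Id-D^2\phi_\sigma)=\sigma(t)$, and put
$F_\sigma=-\kappa\grad\phi_\sigma$. By Lemma \ref{lem:MA}(b), $\phi_\sigma(t)$
is bounded in $C^{2,\alpha}$ and satisfies \eqref{eq:M}, with $M$ independent of
$\sigma$ and $t$. Compactness and uniqueness show that $t\mapsto\phi_\sigma(t)$
is continuous in $C^2$. Thus $F_\sigma$ is admissible with bound $A_0$, and
$[F_\sigma(t)]_\alpha\leq\kappa C_1$. Let $\mathcal T\sigma$ be the density
\eqref{eq:linear} that it generates. This density is continuous in $(x,t)$ by
dominated convergence, and our choice of constants gives
$\mathcal T\sigma\in\mathcal K$.

Let $\sigma,\tilde\sigma\in\mathcal K$. Lemma \ref{lem:OT}, with $\nu=1$, yields
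\[
 \|F_\sigma(t)-F_{\tilde\sigma}(t)\|_{L^2(\T^n)}
 \leq\kappa\lambda^{-1/2}M^2\,W_2(\sigma(t),\tilde\sigma(t)).
\]
Let $X,\tilde X$ be the characteristics of these two forces, issued from the
same random point with law $f_0$, and let $d(t)=\|X(t)-\tilde X(t)\|_{L^2}$.
Since $|\grad F_\sigma|\leq\kappa M$, and since the law of $\tilde X(s)$ has
density at most $\Lambda$,
\[
 d(t)\leq\kappa\int_0^t(t-s)\Big(M\,d(s)
 +\sqrt{\Lambda/\lambda}\;M^2\,W_2(\sigma(s),\tilde\sigma(s))\Big)\dd s .
\]
By Gr\"onwall's inequality,
\begin{equation}\label{eq:contraction}
 W_2\big(\mathcal T\sigma(t),\mathcal T\tilde\sigma(t)\big)\leq d(t)
 \leq C\int_0^tW_2(\sigma(s),\tilde\sigma(s))\dd s .
\end{equation}
So some power of $\mathcal T$ is a contraction, and $\mathcal T$ has a fixed
point. In view of \eqref{eq:lip}, it defines a regular solution.

On a compact time interval, two regular solutions satisfy \eqref{eq:M} with a
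common $M$. The derivation of \eqref{eq:contraction} applies to their densities
and shows that they are equal. Hence so are the forces and the solutions.
\end{proof}

The next a priori estimate does not use periodicity. It will be needed again in
Section \ref{sec:whole}.

\begin{proposition}\label{prop:apriori}
Let $(f,\phi)$ be a regular solution on $[0,T)$, $T<\infty$, with
\[
 \|f_0\|_1\leq K,\qquad|F|\leq A,\qquad\rho\geq\lambda>0 .
\]
Then there are $\alpha\in(0,1)$ and $M$, depending only on
$n,q,\kappa,T,K,A,\lambda$, such that \eqref{eq:M} holds and
\begin{equation}\label{eq:apriori}
 \|f(t)\|_1+\|D^2\psi(t)\|_{C^\alpha}\leq M,\qquad0\leq t<T .
\end{equation}
If $f_0\in\W^k$, then $\|f(t)\|_k$ is bounded on $[0,T)$.
\end{proposition}
\begin{proof}
By \eqref{eq:upper}, $\rho\leq\Lambda$ on $[0,T)$. Lemma \ref{lem:MA}(a), with
$L=A/\kappa$, gives
\begin{equation}\label{eq:Falpha}
 [F(t)]_\alpha\leq C,\qquad0\leq t<T .
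\end{equation}
Let $t_j=j\kappa^{-1/2}$. Suppose that $t_j<T$ and $\|f(t_j)\|_1\leq K_j$, which
is true for $j=0$ with $K_0=K$. The force is admissible by \eqref{eq:onesided}.
Apply Theorem \ref{thm:density} with initial time $t_j$. With
\eqref{eq:Falpha}, it gives
\[
 \|\rho(t)\|_{C^\alpha}\leq CK_j\qquad\text{on }[t_j,t_{j+1}]\cap[0,T).
\]
On the same interval, Lemma \ref{lem:MA}(b) gives
$\|D^2\psi(t)\|_{C^\alpha}\leq M_j$ and $D^2\psi\geq M_j^{-1}\Id$. Then
\eqref{eq:lip} gives $\|f(t)\|_1\leq K_{j+1}$. Here $M_j$ and $K_{j+1}$ depend
only on $K_j$ and the listed quantities. After $\lceil\sqrt\kappa\,T\rceil$
steps we have \eqref{eq:M} and \eqref{eq:apriori}.

Let $f_0\in\W^k$. Assume that $1\leq j\leq k$ and that $\grad F(t)$ is bounded
in $C^{j-1,\alpha}$; we have just proved this for $j=1$. Differentiating the
characteristic equations, we find that the derivatives of orders $1,\dots,j$ of
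$(x,v)\mapsto(X(0),V(0))$ are bounded in $C^\alpha$, uniformly for $t<T$. The
chain rule and \eqref{eq:drift} then bound $\|f(t)\|_j$. If $j<k$, they also
give
\[
 |D_x^jf(x,v,t)-D_x^jf(x',v,t)|\leq C\jb{v}^{-q}|x-x'|^\alpha .
\]
Hence $\rho(t)$ is bounded in $C^{j,\alpha}$, and by Lemma \ref{lem:MA}(b) so is
$\grad F(t)$. Induction on $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:local} provides a unique maximal regular solution. Its
density is continuous and positive on $\T^n\times[0,T_*)$. Suppose that
$T_*<\infty$ and that \eqref{eq:vacuum} fails. Then $\rho$ has a positive lower
bound on $[0,T_*)$. By \eqref{eq:A} and Proposition \ref{prop:apriori},
$\|f(t)\|_1$ is bounded there. Proposition \ref{prop:local} can thus be applied
at any time $t<T_*$ with the same $\tau$, which contradicts maximality. This
proves \eqref{eq:vacuum}.

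Next, let $f_0>0$ on $\T^n\times B_R(v_*)$, and suppose that $A_0T_*<R$. Choose
$r>0$ with $r+A_0T_*<R$. By \eqref{eq:linear} and \eqref{eq:drift}, for all
$t<T_*$,
\begin{equation}\label{eq:lower}
 \rho(x,t)\geq|B_r|\,\inf\big\{f_0(y,w):\ y\in\R^n,\ |w-v_*|\leq r+A_0T_*\big\}>0 .
\end{equation}
This contradicts \eqref{eq:vacuum} and proves \eqref{eq:lifespan}. If $f_0>0$
everywhere, then $R$ is arbitrary and $T_*=\infty$.

The persistence of $\W^k$ is part of Proposition \ref{prop:apriori}. Finally,
let $f_0$ belong to the space $\mathcal S$ of smooth functions whose derivatives
all decay rapidly in $v$. The preceding bounds hold for every $k$ and $q$. Since
$f$ is continuous, $t\mapsto f(t)$ is continuous in $\mathcal S$. Assume that
this map is of class $C^m$. Then $t\mapsto\rho(t)$ is $C^m$ in each
$C^{k,\alpha}(\T^n)$. The map $\phi\mapsto\det(\Id-D^2\phi)$ is smooth from
$\{\phi\in C^{k+2,\alpha}(\T^n):\phi(0)=0\}$ to the functions of mean one in
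$C^{k,\alpha}(\T^n)$, and its derivative is invertible where $D^2\psi>0$. By the
inverse function theorem, $t\mapsto\phi(t)$ is $C^m$ in each $C^{k+2,\alpha}$.
Equation \eqref{eq:vlasov} now shows that $t\mapsto f(t)$ is $C^{m+1}$ in
$\mathcal S$. By induction, $f$ and $\phi$ are $C^\infty$.
\end{proof}

The alternative \eqref{eq:vacuum} does occur.

\begin{proposition}\label{prop:example}
For every $t_*>0$ with $A_0t_*^2<\frac12$, there is a probability density
$f_0\in C_c^\infty(\T^n\times\R^n)$ with $\rho_0\equiv1$ and $T_*\leq t_*$.
\end{proposition}
\begin{proof}
Let $a\geq0$ be smooth and periodic, with mean one and $a=0$ on $B_{1/4}(0)$.
Let $b\geq0$ be smooth and compactly supported, with
$\sum_{k\in\Z^n}b(\cdot+k)=1$. Set
\[
 f_0(x,v)=t_*^n\,a(x+t_*v)\,b(t_*v).
\]
Then $\rho_0(x)=\int_{\R^n}a(x+w)b(w)\dd w=1$. Suppose that $T_*>t_*$. Every
characteristic with $X(t_*)=0$ satisfies
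$|X(0)+t_*V(0)|\leq\frac12A_0t_*^2<\frac14$. Hence $\rho(0,t_*)=0$, which is
impossible for a regular solution.
\end{proof}

\section{Weak solutions, particles and the cold limit}\label{sec:stability}
In this section we work on the torus, and we compare regular solutions with much
rougher objects. The following definition covers all of them.

\begin{definition}[Generalized solution]
Let $\nu$ be a probability measure on $\T^n$. Let $X,V,Y$ be jointly measurable
$\R^n$-valued random processes on $[0,T]$, with $V(0)\in L^2$ and
\[
 X(t)=X(0)+\int_0^tV\dd s,\qquad V(t)=V(0)+\kappa\int_0^t(Y-X)\dd s .
\]
Assume that, for almost every $t$, the law of $Y(t)$ is $\nu$ and the pair
$(X(t),Y(t))$ is optimal. Then the family $\mu(t)$ of laws of $(X(t),V(t))$ on
$\T^n\times\R^n$ is called a generalized solution with background $\nu$.
\end{definition}

There are two main examples. By a \emph{weak solution} we mean a narrowly
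continuous family of probability densities $f(t)$, with locally bounded kinetic
energy, which solves \eqref{eq:vlasov} in the sense of distributions, where
$x-\grad\phi(x,t)$ is the optimal map from $\rho(t)$ to $1$. The superposition
principle \cite[Theorem 8.2.1]{AGS} says that a narrowly continuous probability
solution of a continuity equation, whose velocity field is square integrable
with respect to it, consists of the time marginals of a probability measure on
integral curves. Hence a weak solution is a generalized solution, with $\nu=1$
and $Y=X-\grad\phi(X,t)$.

The second example is the \emph{particle model} of \cite{Br00}. Given
$a_1,\dots,a_N\in\T^n$, it reads
\begin{equation}\label{eq:particles}
 \ddot X_i=\kappa(Y_i-X_i),\qquad i=1,\dots,N .
\end{equation}
Here the $\dot X_i$ are absolutely continuous, and at almost every time
$(Y_1,\dots,Y_N)$ minimizes $\sum|Y_i-X_i|^2$ among the $N$-tuples which agree
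modulo $\Z^n$ with a permutation of $(a_1,\dots,a_N)$. Choosing the index $i$ at
random, we see that $\mu_N=\frac1N\sum\delta_{(X_i,\dot X_i)}$ is a generalized
solution with background $\nu_N=\frac1N\sum\delta_{a_i}$.

The next estimate follows the coupling method of Dobrushin \cite{Do} and Loeper
\cite{Lo06}.

\begin{proposition}\label{prop:stability}
Let $\mu$ be either a regular solution of \eqref{eqs:VMA} on $[0,T]$, or the
measure $\rho\,\delta(v-u)$ of a classical solution of \eqref{eq:EMA} on
$[0,T]$. Assume that its potential satisfies \eqref{eq:M}. Then every
generalized solution $\tilde\mu$ with background $\nu$ satisfies
\[
 W_2\big(\mu(t),\tilde\mu(t)\big)\leq
 Ce^{Ct}\Big(W_2\big(\mu(0),\tilde\mu(0)\big)+W_2(\nu,1)\Big),\qquad0\leq t\leq T,
\]
where $C$ depends only on $\kappa$ and $M$.
\end{proposition}
\begin{proof}
Let $(\tilde X,\tilde V,\tilde Y)$ represent $\tilde\mu$. After enlarging the
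probability space, we can choose $(X(0),V(0))$ with law $\mu(0)$ at $L^2$
distance $W_2(\mu(0),\tilde\mu(0))$ from $(\tilde X(0),\tilde V(0))$. Let
$(X,V)$ follow the characteristics of the force $F=\kappa(\grad\psi-x)$ of
$\mu$. In both cases the law of $(X(t),V(t))$ is $\mu(t)$. We have
\[
 \frac{\mathrm d}{\mathrm dt}(\tilde V-V)
 =\kappa\big(\tilde Y-\grad\psi(\tilde X,t)\big)+F(\tilde X,t)-F(X,t).
\]
The $W_2$ distance from the law of $\tilde X(t)$ to $\rho(t)$ is at most
$\|\tilde X-X\|_{L^2}$. By Lemma \ref{lem:OT}, for almost every $t$ the $L^2$
norm of the right-hand side is therefore at most
\[
 \kappa(M^2+M)\|\tilde X-X\|_{L^2}+\kappa M\,W_2(\nu,1).
\]
It remains to apply Gr\"onwall's inequality to
$\|\tilde X-X\|_{L^2}+\|\tilde V-V\|_{L^2}$.
\end{proof}

For positive data, Theorem \ref{thm:main} supplies \eqref{eq:M} on every
interval $[0,T]$. We thus obtain the following statements, which are global in
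time.

\begin{corollary}[Uniqueness and mean-field limit]
Let $f_0\in\W^1$ be a positive probability density on $\T^n\times\R^n$, and let
$f$ be its global regular solution. Then every weak solution with datum $f_0$
coincides with $f$. Moreover, for every $T<\infty$ there is $C_T$, independent
of $N$, such that all solutions of \eqref{eq:particles} satisfy
\[
 \sup_{0\leq t\leq T}W_2\big(\mu_N(t),f(t)\big)
 \leq C_T\Big(W_2\big(\mu_N(0),f_0\big)+W_2(\nu_N,1)\Big).
\]
\end{corollary}

\begin{corollary}[Cold limit]\label{cor:cold}
Let $(\rho,u,\phi)$ solve the EMA system \eqref{eq:EMA} on $\T^n\times[0,T]$,
with $\rho,u$ of class $C^1$ and $\Id-D^2\phi$ continuous and positive definite.
Then the global solutions $f^\vartheta$ with data \eqref{eq:maxwellian} satisfy
\[
 \sup_{0\leq t\leq T}W_2\big(f^\vartheta(t),\,\rho(t)\,\delta(v-u(t))\big)\leq C\sqrt\vartheta,
\]
with $C$ independent of $\vartheta$.
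\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:stability} with $\mu=\rho\,\delta(v-u)$,
$\tilde\mu=f^\vartheta$ and $\nu=1$. The initial distance is at most
$\sqrt{n\vartheta}$.
\end{proof}

\section{Beyond periodicity: the whole space}\label{sec:whole}

\subsection{Localized perturbations of a homogeneous state}
We prove Theorem \ref{thm:whole} by letting the period tend to infinity. The
bound \eqref{eq:A} grows with the period, so the main task is to replace it. We
also need a uniqueness statement for \eqref{eq:MA} on $\R^n$.

\begin{lemma}\label{lem:elliptic}
Let $\phi,\tilde\phi\in C^2(\R^n)$ have gradients in $L^2(\R^n)$, and let
$\psi,\tilde\psi$ satisfy \eqref{eq:M}. If
$\det D^2\psi-\det D^2\tilde\psi=\grad\cdot b$ with $b\in L^2(\R^n)$, then
\[
 \|\grad\phi-\grad\tilde\phi\|_{L^2}\leq M^{n-1}\|b\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Let $w=\psi-\tilde\psi=\tilde\phi-\phi$. By \eqref{eq:piola},
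$\grad\cdot(\mathsf A\grad w)=\grad\cdot b$, with
$M^{1-n}\Id\leq\mathsf A\leq M^{n-1}\Id$. Every gradient in $L^2(\R^n)$ is an
$L^2$ limit of gradients of test functions. Hence
$\int\mathsf A\grad w\cdot\grad w=\int b\cdot\grad w$, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:whole}]
For $\ell>2R_0$, let $f_0^\ell$ be the function which has period $\ell$ in each
$x_i$ and equals $f_0$ for $x\in[-\frac\ell2,\frac\ell2]^n$. Its density has
mean one, and $\|f_0^\ell\|_1=\|f_0\|_1$. System \eqref{eqs:VMA} is invariant
under
\[
 f\mapsto\ell^nf(\ell x,\ell v,t),\qquad\phi\mapsto\ell^{-2}\phi(\ell x,t).
\]
So Theorem \ref{thm:main} gives a global regular solution $(f^\ell,\phi^\ell)$
on $\T^n_\ell=\R^n/\ell\Z^n$, with $|\grad\phi^\ell|\leq\frac12\ell\sqrt n$. Fix
$T<\infty$. In what follows $t\leq T$, and constants may depend on $T$ but not
on $\ell$.

\smallskip\noindent\emph{Step 1: an $L^2$ bound on the force.}
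In this step $W_2$ is the distance between measures of mass $\ell^n$ on
$\T^n_\ell$, without normalization. Set
\[
 e(t):=W_2(\rho^\ell(t),1)=\Big(\int_{\T^n_\ell}\rho^\ell\,|\grad\phi^\ell|^2\dd x\Big)^{1/2}.
\]
We compare $\rho^\ell$ with the density of free transport,
\[
 \bar\rho(x,t)=1+\int_{\R^n}h(x-tv,v)\dd v,\qquad h=f_0^\ell-f_\infty .
\]
Since $\rho_0-1$ has integral zero, it is the divergence of an $L^2$ field $b_0$
supported in $\overline{B}_{R_0}$: solve a Neumann problem in this ball and
extend the gradient by zero. Extending $b_0$ periodically, we have
\[
 \bar\rho-1=\grad\cdot b,\qquad b=b_0-\int_0^t\!\int_{\R^n}v\,h(x-sv,v)\dd v\dd s .
\]
As $\|h(\cdot,v)\|_{L^2(\T^n_\ell)}\leq C\jb{v}^{-q}$, it follows that
$\|b(t)\|_{L^2(\T^n_\ell)}\leq C$. We now argue as in \cite{Pe}. The path of
densities $1+\theta(\bar\rho-1)\geq1-\theta$, $0\leq\theta\leq1$, has momentum
$-b$. The Benamou-Brenier formula \cite{BB} therefore gives
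\[
 W_2(\bar\rho(t),1)\leq\int_0^1(1-\theta)^{-1/2}\|b(t)\|_{L^2}\dd\theta\leq C .
\]
On the other hand, the characteristic issued from $(x,v)$ at time zero satisfies
\[
 X(t)-x-tv=-\kappa\int_0^t(t-s)\grad\phi^\ell(X(s),s)\dd s .
\]
The $L^2(f_0^\ell)$ norm of the left-hand side bounds
$W_2(\rho^\ell(t),\bar\rho(t))$. Hence
\[
 e(t)\leq C+\kappa\int_0^t(t-s)e(s)\dd s,
\]
and Gr\"onwall's inequality gives $e(t)\leq C$.

\smallskip\noindent\emph{Step 2: an $L^\infty$ bound on the force.}
We use the monotonicity of optimal maps, in the spirit of \cite{BJR}. Fix $t$,
and let $d(y)=(\grad\psi^\ell)^{-1}(y)-y$, so that
$d(\grad\psi^\ell(x))=\grad\phi^\ell(x)$ and $\|d\|_{L^2(\T^n_\ell)}=e(t)$. Fix
$y_0$, and put $d_0=d(y_0)$ and $L=|d_0|$. Let $U$ be the ball with center
$y_0+\frac12d_0$ and radius $L/(4\sqrt n)\leq\ell/8$; it embeds in $\T^n_\ell$.
The map $y\mapsto y+d(y)$ is monotone, so for $y\in U$,
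\[
 d(y)\cdot(y-y_0)\geq d_0\cdot(y-y_0)-|y-y_0|^2
 =\tfrac14L^2-\big|y-y_0-\tfrac12d_0\big|^2\geq\tfrac3{16}L^2 .
\]
Since $|y-y_0|\leq\frac34L$, we get $|d|\geq\frac14L$ on $U$. Thus
$L^{n+2}\leq C\,e(t)^2$, and we conclude that $\kappa|\grad\phi^\ell|\leq A$
with $A$ independent of $\ell$.

\smallskip\noindent\emph{Step 3: passage to the limit.}
The infimum of $f_0^\ell$ over $\{|v|\leq1+AT\}$ is positive and independent of
$\ell$. As in \eqref{eq:lower}, it follows that $\rho^\ell\geq\lambda>0$.
Proposition \ref{prop:apriori} now gives \eqref{eq:M} and \eqref{eq:apriori}
uniformly in $\ell$, and Step 1 gives
$\|\grad\phi^\ell(t)\|_{L^2(\T^n_\ell)}\leq C$. By \eqref{eq:vlasov}, the
functions $f^\ell$ are uniformly Lipschitz on compact sets of $(x,v,t)$. A
diagonal argument yields a sequence $\ell\to\infty$ along which $f^\ell\to f$
and $\rho^\ell\to\rho=\int f\dd v$, locally uniformly for $t\in[0,\infty)$.

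For each $t$, the potentials $\phi^\ell(t)$ are precompact in $C^2_{\rm loc}$.
Every limit point solves \eqref{eq:MA} with density $\rho(t)$, vanishes at the
origin, and inherits all the preceding bounds. In particular its gradient lies
in $L^2(\R^n)$. By Lemma \ref{lem:elliptic} with $b=0$, there is only one such
function $\phi(t)$. Hence $\phi^\ell(t)\to\phi(t)$ in $C^2_{\rm loc}$. The same
compactness and uniqueness show that $t\mapsto\phi(t)$ is continuous in
$C^2_{\rm loc}$. The forces are uniformly bounded, uniformly Lipschitz in $x$,
and pointwise convergent, so the characteristics converge as well. Thus
$(f,\phi)$ is a global regular solution with the required $L^2$ bound. The
persistence of $\W^k$ follows from Proposition \ref{prop:apriori}.

\smallskip\noindent\emph{Step 4: uniqueness.}
Let $(\tilde f,\tilde\phi)$ be another such solution, and set
\[
 \mathcal N(t)=\big\|\jb{v}^{q/2}(f-\tilde f)(t)\big\|_{L^2(\R^n\times\R^n)}.
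\]
Along the characteristic of $F$ through $(x,v)$ at time $t$, the function $f$ is
constant, while $\tilde f$ changes at a rate of at most
$C\jb{V(s)}^{-q}|F-\tilde F|(X(s),s)$. The flow preserves the Lebesgue measure,
and it changes $\jb{v}$ by a bounded factor. Since $q>n$, we get
\[
 \mathcal N(t)\leq C\int_0^t\|\grad\phi(s)-\grad\tilde\phi(s)\|_{L^2}\dd s .
\]
Integrating \eqref{eq:vlasov} in $v$ and in time gives
\[
 \rho-\tilde\rho=\grad\cdot b,\qquad b=-\int_0^t\!\int_{\R^n}v\,(f-\tilde f)\dd v\dd s .
\]
Since $q>n+2$, the Cauchy-Schwarz inequality gives
$\|b(t)\|_{L^2}\leq C\int_0^t\mathcal N\dd s$. By Lemma \ref{lem:elliptic},
$\|\grad\phi(t)-\grad\tilde\phi(t)\|_{L^2}$ obeys a bound of the same form.
Gr\"onwall's inequality yields $\mathcal N\equiv0$ and $\phi=\tilde\phi$.
\end{proof}

\subsection{Vacuum, zero temperature and attractive forces}
Three cases are not settled by our argument.

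The first is the evolution after vacuum has formed. Theorem \ref{thm:density}
does not need a lower bound on $\rho$, but Lemma \ref{lem:MA} does. We do not
know whether weak solutions remain unique beyond $T_*$.

The second is the EMA system \eqref{eq:EMA} with general data. Our estimates
depend on $\|f_0\|_1$, which tends to infinity as $\vartheta\to0$ in
\eqref{eq:maxwellian}. Some such loss is unavoidable, since EMA solutions can
blow up. Our results provide a globally smooth approximation of \eqref{eq:EMA},
but they do not determine which of its own solutions are global.

The third is the attractive sign $\kappa<0$, known as Monge-Amp\`ere gravitation
\cite{Br15}. The force is still bounded, and it is still H\"older continuous for
positive data. However, inequality \eqref{eq:onesided} is reversed. It no longer
prevents conjugate points on short time intervals, and the proof of Proposition
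\ref{prop:twopoint} does not apply.

\end{document}
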